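\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fthm}{Theorem}
\newtheorem{fcor}[fthm]{Corollary}
\newtheorem{fques}[fthm]{Open Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gp}{\mathfrak p}
\newcommand{\br}{\mathbf r}
\newcommand{\bq}{\mathbf q}
\newcommand{\af}{\mathrm{af}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hom}{\mathrm{Hom}}
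\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RHom}{\mathbb R\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}

\title{Enumerative meaning of the quantum $K$-theory\\ of flag manifolds of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Schubert structure constant of the quantum $K$-ring of the flag manifold of $SL(n)$ is, up to the expected sign, a number of rational curves. The curves meet three Schubert cells, satisfy an explicit system of further equations, and lie in a polydisc. Each is counted with multiplicity one. By Kato's theorem, the same holds for the Pontryagin product on the $K$-group of the affine Grassmannian. The proof uses a Riemann--Roch formula without denominators for Gromov--Witten varieties, and a dimension estimate for Higgs fields between two different parabolic bundles.
\end{abstract}

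\section*{Introduction}

Let $G=SL(n,\C)$, let $W$ be its Weyl group, and let $\cB$ and $\mathrm{Gr}$ be its flag manifold and its affine Grassmannian. The quantum $K$-ring of $\cB$ (\cite{Giv,Lee}) has a basis of Schubert classes $\cO^w$ $(w\in W)$, with structure constants
$$\cO^u\star\cO^v=\sum_{w,\gamma}N_{u,v}^{w,\gamma}\,\cO^wQ^\gamma .$$
Kato \cite{Kat} identified this ring, after localization, with the $K$-group of the semi-infinite flag manifold. He deduced that the $N_{u,v}^{w,\gamma}$ are also the structure constants of the Pontryagin product on $K(\mathrm{Gr})$. This paper is about what these integers count.

Let $M$ be the variety of maps $f:\P^1\to\cB$ of degree $\gamma$ that send $1,\infty,0$ to general translates of the Schubert cells of $u,v,w_0w$. If it is not empty, its dimension is
$$k=\ell(w)+2|\gamma|-\ell(u)-\ell(v).$$
For $k=0$, the constant $N_{u,v}^{w,\gamma}$ is a Gromov--Witten invariant, the number of points of $M$. For $k>0$, the definition only presents it as an alternating sum of Euler characteristics.

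Much has been learned recently. Buch, Chaput, Mihalcea and Perrin \cite{BCMP26} proved the long-conjectured inequality $(-1)^kN_{u,v}^{w,\gamma}\ge0$, for all $G/P$ and equivariantly; see also \cite{FGLX,Pos}. Like Brion's proof for $\gamma=0$ \cite{Bri}, theirs rests on Kawamata--Viehweg vanishing, and so it exhibits a vector space rather than a set. For $k=0$ and $\gamma=0$ there are now positive rules \cite{Lam,ST}, and Hodges and Yin \cite{HY} showed that these constants are in $\#\mathrm P$. In quantum $K$-theory, positive rules are known when one factor is special, as in the Pieri formulas \cite{NNS,Sam}.

Our main result gives a count for all $u,v,w$ and $\gamma$. The jet of $f\in M$ at $0$ determines numbers $c_1(f),\dots,c_m(f)$, by a continued fraction algorithm along a word in the affine Weyl group. We also fix a very general curve $f'$ of the same type, for other translates of the cells. Certain matrix-valued one-forms on $\P^1$ that carry the flag $f'$ strictly into the flag $f$ then form a linear subspace $\cN_f\subset\C^m$ of codimension $k$ (\S\ref{ss:count}).

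\begin{fthm}[$\doteq$ Theorem \ref{main}]\label{fmain}
Choose $\psi_1,R_1,\psi_2,R_2,\dots,\psi_m,R_m$ in this order, with each $\psi_j\in\C$ very general and small enough, and each $R_j$ large enough, in terms of the earlier choices. Then
$$(-1)^kN_{u,v}^{w,\gamma}=\#\bigl\{f\in M\ \big|\ (\psi_1,\dots,\psi_m)\in\cN_f,\ \ |c_j(f)|<R_j\text{ for all }j\bigr\},$$
and every solution is nondegenerate.
\end{fthm}

\begin{fcor}[$\doteq$ Corollary \ref{pont}]
Every structure constant of the Pontryagin product on $K(\mathrm{Gr})$, in the basis of structure sheaves of Schubert varieties, is up to sign such a number of rational curves.
\end{fcor}

The first step is to turn an Euler characteristic into a Chern number. We compactify $M$ by a smooth variety of flags of subsheaves $F_1\subset\dots\subset F_n$ of a parabolic bundle on $\P^1$. Its tangent class is $\sum_i\RHom(F_i,F_{i+1}/F_i)$. Freezing the second argument has the following effect.

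\begin{fthm}[$\doteq$ Theorem \ref{RR}]\label{fRR}
Let $Z$ be this compactification, and let $L_i$ be the fixed parabolic line bundle with the same class as $F_i/F_{i-1}$. Then the three-point $K$-theoretic Gromov--Witten invariant is
$$\chi(\cO_Z)=\int_Z c_k\Bigl(\sum_i\RHom(F_i,L_{i+1})\Bigr).$$
\end{fthm}

The second step is to find a section of a related vector bundle whose zeros we can control. The conormal vectors of the usual theory are nilpotent Higgs fields. After freezing, they become maps from one bundle to another, which we call mixed Higgs fields. Laumon's bound on the dimension of the global nilpotent cone \cite{Lau} comes from symplectic geometry, and no symplectic form is available for mixed fields. The bound holds nevertheless.

\begin{fthm}[$\doteq$ Theorem \ref{cone}]\label{fcone}
Fix a very general source. The parabolic bundles that receive a family of mixed Higgs fields of dimension at least $e$ have codimension at least $e$.
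\end{fthm}

Theorems \ref{fRR} and \ref{fcone} come from one observation. A correspondence on $Z$ that misses the diagonal has holomorphic Lefschetz number zero. On the other hand, if it extends to the total space of the family of the varieties $Z$, which is unirational, then its Lefschetz number is its degree.

Several of our tools have precedents. Cutting out a diagonal with a $\Hom$ complex goes back to Ellingsrud and Str{\o}mme \cite{ES}. Riemann--Roch formulas without denominators are known for permutohedral varieties \cite{BEST}. For $k=0$ and $\gamma=0$, separating the two arguments of the tangent complex underlies Belkale's invariants \cite{Bel} and the $B\times B$-action in \cite{Lam}. The successive choice of the $\psi_j$ is an analytic version of the St\"uckrad--Vogel algorithm \cite{Vog}. The use of affine Demazure operators to pass between $\mathrm{Gr}$ and rational curves is from \cite{Kat}.

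The paper is arranged as follows. Section one collects the results that we quote. Section two expresses $N_{u,v}^{w,\gamma}$ through a smooth variety with a normal crossing boundary, and proves Theorem \ref{fRR}. Section three proves Theorem \ref{fcone}. Section four proves Theorem \ref{fmain} and works out an example.

We should be clear about the limits of Theorem \ref{fmain}. It concerns type $A$ and the non-equivariant ring. The sign statement that it implies is already known. It is a geometric count, and it falls short of a combinatorial rule in the sense of $\#\mathrm P$, because we have no polynomial bound on the precision needed to separate the solutions. In cohomology, such bounds give membership in $\#\mathrm P/\mathrm{poly}$ \cite{HY0}.

\begin{fques}
Can the parameters in Theorem \ref{fmain} be chosen so that they, and certificates for all the solutions, have polynomially many bits? Is there an analogue of Theorem \ref{fmain} outside type $A$?
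\end{fques}

\section{Preliminaries}

We work over $\C$ and assume $n\ge2$. A very general point is one outside a countable union of proper closed subsets. Varieties may be disconnected. We write $[P]$ for $1$ or $0$ according as a statement $P$ is true or false.

\subsection{Affine Weyl group and semi-infinite flags}\label{ss:si}

Let $\cB^\circ(w)\subset\cB$ be the Schubert cell of codimension $\ell(w)$, and let $\cO^w$ be the class of the structure sheaf of its closure. We identify $H_2(\cB,\Z)$ with the coroot lattice $Q^\vee$ as in \cite{Kat}. For $\beta\in Q^\vee$, let $-\beta_i$ be the degree on $\beta$ of the tautological subbundle of rank $i$. Thus $\beta_0=\beta_n=0$. We set $|\beta|:=\sum_i\beta_i$, and write $\beta\ge0$ if all $\beta_i\ge0$.

The affine Weyl group $W_\af=\{wt_\beta\}$ has simple reflections $s_r$ $(r\in\Z/n)$ and Bruhat order $\le$. Let $W_\af^-$ be the set of minimal representatives of $W_\af/W$. It contains $wt_\mu$ for $w\in W$ and strictly antidominant $\mu$. For such $\mu$ and $y\in W_\af^-$, we have $\ell(yt_\mu)=\ell(y)+\ell(t_\mu)$. The semi-infinite order is defined by
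$$x\preceq y\iff xt_\mu\le yt_\mu\text{ for all sufficiently antidominant }\mu.$$
It is invariant under right translations. Let $D_rx$ be the larger of $x$ and $s_rx$ for $\preceq$.

Extend the standard basis $e_{1-n},\dots,e_0$ of $\C^n$ to vectors $e_a\in\C(\!(z)\!)^n$ $(a\in\Z)$ by $e_{a-n}=ze_a$. Let $\Lambda_a$ be the $\C[\![z]\!]$-span of the $e_b$ with $b\le a$. The stabilizer of the chain $\Lambda=(\Lambda_a)$ in $G(\!(z)\!)$ is the Iwahori subgroup $\mathbf I$. Two chains are \emph{$r$-adjacent} if they agree at all $a\not\equiv r$ mod $n$. The chains $r$-adjacent to a given one form a $\P^1$.

A \emph{semi-infinite flag} is a complete flag in $\C(\!(z)\!)^n$ together with Pl\"ucker vectors $\upsilon_i\in\wedge^i\C(\!(z)\!)^n$ $(0<i<n)$, each given up to a constant.

\begin{thm}[\cite{FM,KNS}; see {\cite[\S1.4--1.5]{Kat}}]\label{si}
The $\mathbf I$-orbits of semi-infinite flags are indexed by $W_\af$, and their closure order is $\preceq$. Moreover:
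\begin{enumerate}
\item The orbit of $wt_\beta$ consists of the flags such that each $z^{-\beta_i}\upsilon_i$ is regular and nonzero at $z=0$, and these values define a point of $\cB^\circ(w)$. In particular, $w't_{\beta'}\preceq wt_\beta$ implies $\beta'\ge\beta$.
\item Suppose that a flag has position $x$ relative to a chain. Then it has position $D_rx$ relative to all $r$-adjacent chains but one. Relative to the exceptional chain, its position is the other element of $\{x,s_rx\}$.
\end{enumerate}
\end{thm}

\begin{lem}\label{mob}
Let $\xi=s_{r_1}\cdots s_{r_m}$ be a reduced expression of an element of $W_\af^-$. For $J\subset\{1,\dots,m\}$, let $\xi_J$ be obtained from $D_{r_1}\cdots D_{r_m}e$ by omitting the operators with $j\in J$. Then $\xi_\emptyset=\xi$, each of the $m$ steps being a strict increase, and $\xi_J\preceq\xi$. For $y\in W_\af^-$ we have
$$\sum_J(-1)^{|J|}\,[\,y\preceq\xi_J\,]=\delta_{y,\xi}.$$
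\end{lem}

\begin{proof}
By additivity of lengths, $\preceq$ and $\le$ agree on $W_\af^-$. If $\eta\in W_\af^-$ and $s_r\eta\notin W_\af^-$, then $s_r\eta=\eta s_i$ with $i\ne0$. As $s_it_\mu<t_\mu$ for strictly antidominant $\mu$, we get $D_r\eta=\eta$. Hence $D_r$ acts on $W_\af^-$ as the usual Demazure operator of $W_\af/W$. This gives the first assertions.

Write $\xi=s_r\xi'$ with $r=r_1$, and let $y^\flat\in W_\af^-$ be the Bruhat minimum of $y$ and $s_ry$. By the lifting property, $y\le D_r\eta$ if and only if $y^\flat\le\eta$. By induction on $m$, the sum is $\delta_{y^\flat,\xi'}-\delta_{y,\xi'}=\delta_{y,\xi}$.
\end{proof}

\subsection{Quantum $K$-group of $\cB$}

Set $S:=\cB\times\cB$. For $\sigma\in S$, $u,v\in W$ and $x=wt_{-\beta}$, let $M_\sigma(u,v,x)$ be the variety of maps $f:\P^1\to\cB$ of degree $\beta$ such that $f(0)\in\cB^\circ(w)$, and such that $f(1)$ and $f(\infty)$ lie in the cells of $u$ and $v$ relative to the two flags of $\sigma$. We set
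$$\chi(u,v,x):=\chi\bigl(\overline{\mathcal M}_{0,3}(\cB,\beta),\ \mathrm{ev}_1^*\cO^u\cdot\mathrm{ev}_2^*\cO^v\cdot\mathrm{ev}_3^*\cO^w\bigr),$$
which is zero unless $\beta\ge0$.

\begin{thm}\label{GW}
\begin{enumerate}
\item {\rm(\cite[\S4]{BM}, \cite[\S3]{BCMP13})} For general $\sigma$, the variety $M_\sigma(u,v,x)$ is open and dense in a projective variety with rational singularities, whose structure sheaf has Euler characteristic $\chi(u,v,x)$.
\item {\rm(\cite{BCMP13}, \cite[\S4.1, \S4.3]{Kat})} We have $\chi(u,e,x)=[\,w_0u\preceq x\,]$.
\end{enumerate}
\end{thm}

The product $\star$ is characterized by the equality of the three-point functions of $(a,b,c)$ and $(a\star b,1,c)$. By Theorem \ref{GW} 2), this reads
\begin{equation}\label{defN}
\chi(u,v,x)=\sum_{w\in W,\ \gamma\ge0}N_{u,v}^{w,\gamma}\ [\,w_0wt_{-\gamma}\preceq x\,].
\end{equation}

\subsection{Parabolic bundles}\label{ss:par}

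Let $\mathbb X$ be $\P^1$ with orbifold points of order $n$ at $0,1,\infty$. A vector bundle $V$ on $\mathbb X$ is a bundle on $\P^1$, called its underlying bundle, with an $n$-periodic lattice chain at each of the three points. We denote the chain at $0$ by $(V_a)_{a\in\Z}$. Here $V_{a-n}=zV_a$, and $V_0$ is the completion of the underlying bundle. Degrees always refer to underlying sheaves. Let $V\langle d\rangle$ be the twist with $V\langle d\rangle_a=V_{a+d}$.

We use the following standard facts (\cite{GL,Hei,OS}).
\begin{itemize}
\item Coherent sheaves on $\mathbb X$ satisfy $\Ext^2=0$ and $\Ext^1(A,B)^*\cong\Hom(B,A\otimes\omega)$. A map $V'\to V\otimes\omega$ is a matrix-valued one-form, regular away from the three points. Near $0$ it has the form $\hat\phi\,dz/z$ with $\hat\phi(V'_a)\subset V_{a-1}$, and likewise near $1$ and $\infty$.
\item The stack of coherent sheaves is smooth, of dimension $-\chi(A,A)$ at $A$. Taking graded pieces is a smooth morphism from the stack of filtered sheaves.
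\item Quot schemes with quotients of a fixed class are projective.
\item A torsion sheaf $T$ has $\chi(T,T)\ge0$, with equality only if its class is a multiple of the class of an ordinary point.
\end{itemize}

Let $\Bun$ be the stack of bundles of rank $n$ and degree $0$ whose three chains have one-dimensional successive quotients. For $\sigma\in S$, let $V_\sigma\in\Bun$ be the trivial bundle with the chain $\Lambda$ at $0$ and the flags $\sigma$ at $1$ and $\infty$. The map $S\to\Bun$ is a torsor over an open substack under a Borel subgroup of $GL(n)$. In particular, it is smooth.

A complete flag of subbundles $F_\bullet$ of $V\in\Bun$ has positions $u,v\in W$ at $1$ and $\infty$. Nowhere vanishing sections of the $\det F_i$ over $\P^1\setminus\{0\}$ make it a semi-infinite flag, with a position $x\in W_\af$ relative to the chain at $0$. We call $\tau=(u,v,x)$ its \emph{type}. The type and the line bundles $L_i:=F_i/F_{i-1}$ on $\mathbb X$ determine each other, and every triple occurs. If $x=wt_{-\beta}$, then $\deg F_i=-\beta_i$. The flags of subbundles of type $\tau$ in $V_\sigma$ are the points of $M_\sigma(\tau)$.

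\subsection{The holomorphic trace}

Let $Z$ be smooth projective of pure dimension $k$. A class $\Gamma\in CH^k(Z\times Z)$ has a cycle class in $H^k(Z\times Z,\Omega^k)$. Project it to $H^k(Z\times Z,\mathrm{pr}_1^*\Omega^k_Z)$, restrict to the diagonal $\Delta$, and integrate. We call the result $\tr\,\Gamma$.

\begin{lem}\label{trace}
\begin{enumerate}
\item We have $\tr\,[\Delta]=\chi(\cO_Z)$.
\item If $\Gamma$ is represented by a cycle disjoint from $\Delta$, then $\tr\,\Gamma=0$.
\item Let $\iota:Z\to X$ be a morphism to a connected smooth projective variety with $H^{>0}(X,\cO_X)=0$. For $\Gamma\in CH^k(Z\times X)$ and $p'\in X$, we have $\tr\,(1\times\iota)^*\Gamma=\int_{Z\times\{p'\}}\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion is the computation behind the holomorphic Lefschetz formula (\cite[Chap.~3, \S4]{GH}). The relevant component of $[\Delta]$ is the identity of $H^\bullet(Z,\cO_Z)$ under Serre duality, and $\tr$ is its supertrace.

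For the second, the cycle class and its projection lift to cohomology with support in the cycle.

For the third, the K\"unneth formula gives $H^k(Z\times X,\mathrm{pr}_1^*\Omega_Z^k)=H^k(Z,\Omega^k_Z)$. So the projected class has the same restriction to the graph of $\iota$ and to $Z\times\{p'\}$.
\end{proof}

\begin{cor}\label{nondom}
In the setting of Lemma \ref{trace} 3), a closed subset of $Z\times X$ that misses the graph of $\iota$ does not surject onto $X$.
\end{cor}

\begin{proof}
Otherwise it contains an irreducible subvariety $\Gamma$ that is generically finite of some degree $d>0$ over $X$. The refined pullback $(1\times\iota)^*[\Gamma]$ is supported away from $\Delta$. Its trace is therefore both $0$ and $d$.
\end{proof}

\section{Flags at the end of a gallery}

We keep the notation of the previous section. Here we construct the varieties on which the count takes place.

\subsection{Definition and smoothness}

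Fix a type $\tau$, with line bundles $L_1,\dots,L_n$. A \emph{flag of type $\tau$} in $V\in\Bun$ is a chain of subsheaves $0=F_0\subset\dots\subset F_n=V$ such that $F_i/F_{i-1}$ has the class of $L_i$ in $K(\mathbb X)$. It is \emph{saturated} if it consists of subbundles.

Let $\br=(r_1,\dots,r_m)$ be a word in $\Z/n$, not necessarily reduced. A \emph{gallery} of type $\br$ is a sequence $V^0,\dots,V^m\in\Bun$, identified outside $0$, such that the chains of $V^{j-1}$ and $V^j$ at $0$ are $r_j$-adjacent.

\begin{defn}
Let $\cF(\br,\tau)$ be the stack of galleries of type $\br$ with a flag of type $\tau$ in $V^m$. The map $V^0:\cF(\br,\tau)\to\Bun$ is projective. We set
$$X(\br,\tau):=S\times_{\Bun}\cF(\br,\tau),$$
and denote its fibre over $\sigma\in S$ by $Z_\sigma(\br,\tau)$.
\end{defn}

The \emph{$j$-th tail} of a point is obtained by forgetting $V^0,\dots,V^{j-1}$. The tail map to $\cF((r_{j+1},\dots,r_m),\tau)$ is a tower of $\P^1$-bundles.

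\begin{prop}\label{smooth}
The stack $\cF(\br,\tau)$ is smooth and irreducible, and saturated flags are dense in it. If $X(\br,\tau)$ is not empty, it is an irreducible smooth projective unirational variety. In particular, its structure sheaf has no higher cohomology.
\end{prop}

\begin{proof}
The stack of sheaves with the class of $L_i$ is smooth of dimension $-1$. A sheaf of rank one is a sum $L\oplus T$ of a line bundle and a torsion sheaf. Those with given classes of $L$ and $T\ne0$ form a locus of dimension
$$-1-\chi(T,T)-\chi(L,T)<-1.$$
Indeed, both Euler forms are nonnegative, and the second is positive when the first vanishes. Hence $L_i$ is dense in that stack.

By \S\ref{ss:par}, it follows that $\cF(\emptyset,\tau)$ is smooth, with dense saturated locus. That locus is the image of an affine space $A$ parametrizing iterated extensions of the $L_i$. This proves the first assertion for the empty word, and hence for all words.

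The base change of $X(\br,\tau)$ to $A$ is a torsor under a Borel subgroup over an open subset of a tower of $\P^1$-bundles over $A$. It is rational and dominates $X(\br,\tau)$.
\end{proof}

We call $\sigma\in S$ \emph{good} if all of the countably many maps $X(\br,\tau)\to S$ are smooth over $\sigma$. A very general $\sigma$ is good. For good $\sigma$, the variety $Z_\sigma(\br,\tau)$ is empty or smooth of pure dimension
\begin{equation}\label{dim}
k(\br,\tau):=m+\sum_{i<j}\chi(L_i,L_j).
\end{equation}

Let $\partial_j\subset Z_\sigma(\br,\tau)$ be the locus $V^j=V^{j-1}$. It is the zero scheme of the natural map of line bundles
\begin{equation}\label{bdry}
\cA_j:=V^j_{r_j}/V^j_{r_j-1}\longrightarrow\cA_j^+:=V^{j-1}_{r_j+1}/V^{j-1}_{r_j}.
\end{equation}
The scheme $Z_J:=\bigcap_{j\in J}\partial_j$ is the variety $Z_\sigma$ for the word with the letters in $J$ removed. So it is empty or smooth of codimension $|J|$.

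\subsection{Relation with the structure constants}\label{ss:const}

\begin{prop}\label{bir}
Let $\tau=(u,v,x_0)$ and $x=D_{r_1}\cdots D_{r_m}x_0$. For very general $\sigma$, we have
$$\chi(\cO_{Z_\sigma(\br,\tau)})=\chi(u,v,x).$$
If each of the $m$ steps is a strict increase, then $M_\sigma(u,v,x)$ is a dense open subset of $Z_\sigma(\br,\tau)$, disjoint from every $\partial_j$.
\end{prop}

\begin{proof}
Start from a saturated flag in $V^m$, and choose $V^{m-1},\dots,V^0$ in turn. At each step avoid the exceptional chain of Theorem \ref{si} 2), which is a section of the $\P^1$-bundle of choices. This defines a dense open substack of $\cF(\br,\tau)$. On it, the flag induces a saturated flag of type $(u,v,x)$ in $V^0$.

Conversely, start from such a flag in $V^0$, and recover $V^1,\dots,V^m$ in turn. At a strict step, $V^j$ must be the exceptional chain. At any other step, it is an arbitrary non-exceptional chain.

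Hence a dense open subset of $Z_\sigma(\br,\tau)$ is a tower of $\mathbb A^1$-bundles over $M_\sigma(u,v,x)$, with one floor for each step that is not strict. The Euler characteristic of $\cO$ is a stable birational invariant of projective varieties with rational singularities. We conclude by Theorem \ref{GW} 1).
\end{proof}

Now fix $u,v,w\in W$ and $\gamma\ge0$. Choose $\lambda\in Q^\vee$ with
\begin{equation}\label{lambda}
\lambda_{i-1}-2\lambda_i+\lambda_{i+1}>|\gamma|\qquad(0<i<n).
\end{equation}
Then $\lambda-\gamma'$ is strictly antidominant for all $0\le\gamma'\le\gamma$. We choose a reduced expression and a type as follows:
\begin{equation}\label{data}
\xi:=w_0wt_{\lambda-\gamma}=s_{r_1}\cdots s_{r_m}\in W_\af^-,\qquad\tau:=(u,v,t_{-\lambda}).
\end{equation}

\begin{prop}\label{const}
For the data $(\ref{data})$ and very general $\sigma$, the variety $Z:=Z_\sigma(\br,\tau)$ has the following properties.
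\begin{enumerate}
\item It contains $M:=M_\sigma(u,v,w_0wt_{-\gamma})$ as a dense open subset. If it is not empty, its dimension is $k=\ell(w)+2|\gamma|-\ell(u)-\ell(v)$.
\item We have $N_{u,v}^{w,\gamma}=\sum_J(-1)^{|J|}\chi(\cO_{Z_J})$.
\item We have $\Hom(F_i,L_{i+1})=0$ for $0<i<n$, at every point of $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
The first assertion follows from Lemma \ref{mob} and Proposition \ref{bir}.

By Proposition \ref{bir} and (\ref{defN}), the sum in 2) equals
$$\sum_{w',\gamma'}N_{u,v}^{w',\gamma'}\sum_J(-1)^{|J|}\,[\,w_0w't_{\lambda-\gamma'}\preceq\xi_J\,].$$
As $\xi_J\preceq\xi$, only terms with $\gamma'\le\gamma$ contribute. For these, $w_0w't_{\lambda-\gamma'}$ lies in $W_\af^-$. By Lemma \ref{mob}, only the term $(w',\gamma')=(w,\gamma)$ survives.

We prove 3). By Theorem \ref{si} 2), a semi-infinite flag of position $\preceq e$ relative to $V^m$ has position $\preceq\xi$ relative to $V^0$. Apply this to the coordinate flags of a basis of $V^m_0$. By Theorem \ref{si} 1), we obtain
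$$\wedge^iV_0^m\subset z^{\lambda_i-\gamma_i}\wedge^i\Lambda_0.$$
Hence every subsheaf of $V^m$ of rank $i$ has degree at most $\gamma_i-\lambda_i$.

On the other hand, $\deg F_i=-\lambda_i$ and $\deg L_{i+1}=\lambda_i-\lambda_{i+1}$. The kernel of a nonzero map $F_i\to L_{i+1}$ would have rank $i-1$ and degree at least $\lambda_{i+1}-2\lambda_i$. By (\ref{lambda}), this exceeds $\gamma_{i-1}-\lambda_{i-1}$, which is a contradiction.
\end{proof}

\subsection{A Riemann--Roch formula without denominators}

Below, $\RHom$ is taken along $\mathbb X$. For flat families it is a perfect complex of amplitude $[0,1]$ on the base, compatible with base change.

\begin{thm}\label{RR}
Let $\br,\tau$ be arbitrary, let $\sigma$ be good, and set $Z=Z_\sigma(\br,\tau)$ and $k=k(\br,\tau)$. Then
$$\chi(\cO_Z)=\int_Zc_k\Bigl(\sum_{j=1}^m\cA_j^*+\sum_{i=1}^{n-1}\RHom(F_i,L_{i+1})\Bigr).$$
\end{thm}

\begin{proof}
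We may assume $Z\ne\emptyset$. We first rewrite a point of $X:=X(\br,\tau)$ as a single chain of subsheaves of $V^0$.

Let $T_a$ be the simple torsion sheaf at $0$ of index $a\in\Z/n$. It is rigid. For any bundle $U$ we have $\RHom(U,T_a)=(U_a/U_{a-1})^*$. So the subsheaves of $U$ with quotient $T_a$ are parametrized, also in families, by the hyperplanes in $U_a/U_{a-1}$.

Put $r=r_j$. Starting from $V^{j-1}$, take such subsheaves for $a=r,r-1,\dots,r-n+2$ in turn. Each of these steps is forced, since the graded piece in question is a line. Finally take $a=r+1$. The graded piece is now the plane $V^{j-1}_{r+1}/V^{j-1}_{r-1}$. A hyperplane in it is the same as a choice of $V^j$, and the resulting subsheaf is $V^j\langle-1\rangle$.

We twist and concatenate these chains for $j=1,\dots,m$, and end with the $F_i\langle-m\rangle$. This identifies $Z$ with the scheme of all chains
$$0=U^0\subset U^1\subset\dots\subset U^h=V_\sigma$$
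whose successive quotients have certain fixed classes.

On $Z\times X$, let $U^\bullet$ and $U'^\bullet$ be the chains from the two factors, and put $V':=U'^h$. Define $\cT$ as the homotopy fibre of
$$\bigoplus_{0<i<h}\RHom(U^i,V'/U'^i)\longrightarrow\bigoplus_{0<i<h}\RHom(U^i,V'/U'^{i+1}),$$
where $(\theta_i)\mapsto(\theta_i-\theta_{i+1}|_{U^i})$ and $\theta_h=0$. It has a filtration with graded pieces $\RHom(U^i,U'^{i+1}/U'^i)$. Hence it is perfect of amplitude $[0,1]$.

Restrict $\cT$ to $Z\times\{p'\}$. A forced step contributes $0$ to its class, and the last step for the letter $r_j$ contributes $\cA_j^*$. The steps of rank one contribute the $\RHom(F_i,L_{i+1})$. So this restriction has the class in the statement, and $\cT$ has rank $k$.

Now restrict $\cT$ to $Z\times Z$. At a point of $\Delta$, the space $H^0(\cT)$ is the tangent space of the scheme of chains. It has dimension $k$, so $H^1(\cT)=0$ there. Thus the support $Y$ of $H^1(\cT)$ is disjoint from $\Delta$.

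Outside $Y$, the complex $\cT$ is a vector bundle of rank $k$. The maps $U^i\subset V_\sigma\to V_\sigma/U'^i$ form a section of it, whose zero scheme is $\Delta$. By the localization sequence of Chow groups, $c_k(\cT)-[\Delta]$ is represented by a cycle on $Y$. By Lemma \ref{trace} and Proposition \ref{smooth}, we conclude
$$\chi(\cO_Z)=\tr\,c_k(\cT|_{Z\times Z})=\int_{Z\times\{p'\}}c_k(\cT).\qedhere$$
\end{proof}

\section{Mixed Higgs fields}

In this section $\br$ and $\tau$ are arbitrary.

\subsection{A vanishing theorem}

Let $p=(V^\bullet,F_\bullet)$ and $p'=(V'^\bullet,F'_\bullet)$ be points of $\cF(\br,\tau)$. Among the $\C(\!(z)\!)$-linear maps from $V'$ to $V$ on the punctured formal disc at $0$, we consider the lattices
\begin{align*}
\gb_j&:=\{\theta\mid\theta(V'^j_a)\subset V^j_a\text{ for all }a\},\\
\gp_j&:=\{\theta\mid\theta(V'^j_a)\subset V^j_a\text{ for all }a\not\equiv r_j\}.
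\end{align*}
Both $\gb_{j-1}$ and $\gb_j$ are hyperplanes in $\gp_j$.

\begin{defn}
A \emph{mixed Higgs field} from $p'$ to $p$ is a map $\phi:V'^m\to V^m\otimes\omega$ such that $\phi(F'_i)\subset F_{i-1}\otimes\omega$ for all $i$. Write $\phi=\hat\phi\,dz/z$ near $0$, so that $\hat\phi\in\gb_m$. We call $\phi$ \emph{compatible} if $\hat\phi\in\gb_j$ for all $0\le j\le m$.
\end{defn}

A compatible field is an element of $\Hom(V'^0,V^0\langle1\rangle\otimes\omega)$, subject to conditions that are closed in families.

\begin{lem}[cf.\ \cite{Lau}]\label{vs}
If $\sigma$ is good, then every nilpotent map $\phi:V_\sigma\to V_\sigma\otimes\omega$ is zero.
\end{lem}

\begin{proof}
Choose a saturated flag with $\phi(F_i)\subset F_{i-1}\otimes\omega$. As $\sigma$ is good and $S\to\Bun$ is smooth, this flag extends along every first order deformation of $V_\sigma$. So $\Ext^1(V_\sigma,V_\sigma)$ is a quotient of $H^1$ of the sheaf of endomorphisms that preserve the flag. The trace pairing of $\phi$ with that sheaf is zero. Hence $\phi=0$ by Serre duality.
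\end{proof}

\begin{thm}\label{van}
Let $\sigma$ be good, and suppose that $X=X(\br,\tau)$ is not empty. Let $X_\sigma^{\mathrm{bad}}$ be the set of $p'\in X$ that admit a nonzero compatible field to some point of $Z=Z_\sigma(\br,\tau)$. Then $X_\sigma^{\mathrm{bad}}$ is a proper closed subset of $X$.
\end{thm}

\begin{proof}
The pairs $(p,p')\in Z\times X$ with a nonzero compatible field form a closed set. By Corollary \ref{nondom}, it is enough to show that it contains no pair $(p,p)$.

Let $\phi$ be compatible from $p$ to $p$. It lowers a complete flag, so it is nilpotent. Since $\hat\phi$ preserves the chain $\Lambda$, it acts by zero on the lines $\Lambda_a/\Lambda_{a-1}$. Hence $\phi\in\Hom(V_\sigma,V_\sigma\otimes\omega)$, and $\phi=0$ by Lemma \ref{vs}.
\end{proof}

\subsection{The dimension estimate}

For $p'\in\cF(\br,\tau)$ and $V\in\Bun$, let
$$C(p',V)\subset\Hom(V'^0,V\langle1\rangle\otimes\omega)$$
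be the set of fields that are compatible from $p'$ to some $p$ with $V^0=V$. As $\cF(\br,\tau)\to\Bun$ is proper, these sets form a closed family of cones. Hence
$$\Bun_e(p'):=\{V\mid\dim C(p',V)\ge e\}$$
is closed in $\Bun$.

\begin{thm}\label{cone}
There are countably many dense open substacks of $\cF(\br,\tau)$ such that, for $p'$ in their intersection, $\Bun_e(p')$ has codimension at least $e$ for every $e$.
\end{thm}

\begin{proof}
Fix a good $\sigma_0$. For each word $\bq$ with $X(\bq\br,\tau)\ne\emptyset$, let $\mathcal U_\bq\subset\cF(\br,\tau)$ be the image of the complement of $X(\bq\br,\tau)^{\mathrm{bad}}_{\sigma_0}$ under the tail map. The tail map is smooth. So $\mathcal U_\bq$ is open and dense, by Theorem \ref{van} and Proposition \ref{smooth}.

Let $p'$ lie in all $\mathcal U_\bq$. Suppose that $\Bun_e(p')$ has an irreducible component $Y$ of codimension $d<e$.

Any two points of $\Bun$ are joined by a gallery. Indeed, they are isomorphic outside $0$, because $G[z^{-1}]$ surjects onto $G\times G$ by evaluation at $1$ and $\infty$. Their chains at $0$ then differ by an element of $G(\!(z)\!)$, as both bundles have degree zero.

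For each $r$, the relation of $r$-adjacency is given by a $\P^1$-bundle with total space $\Bun$. Saturating an irreducible closed substack under this relation either leaves it unchanged, or gives an irreducible closed substack of codimension one less. By the previous paragraph, only $\Bun$ is unchanged for all $r$. Therefore $d$ suitable saturations turn $Y$ into $\Bun$. In particular, a gallery of some type $\bq$ of length $d$ leads from $V_{\sigma_0}$ to a point $V\in Y$.

Since $C(p',V)$ is not empty, neither is $X(\bq\br,\tau)$. Hence $p'$ is the tail of a point $\tilde p'\notin X(\bq\br,\tau)^{\mathrm{bad}}_{\sigma_0}$. Use our gallery and the first $d$ steps of $\tilde p'$ to define $\gb_0,\dots,\gb_d$.

Each $\phi\in C(p',V)$ has $\hat\phi\in\gb_d$. The further conditions $\hat\phi\in\gb_{d-1},\dots,\hat\phi\in\gb_0$ impose one linear equation each. The closed cone $C(p',V)$ has dimension greater than $d$, so it contains a nonzero solution. This is a compatible field from $\tilde p'$ to a point of $Z_{\sigma_0}(\bq\br,\tau)$, contrary to the choice of $\tilde p'$.
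\end{proof}

\begin{cor}\label{gen}
Suppose that $X(\br,\tau)$ is not empty. Choose a very general $p'\in X(\br,\tau)$, and then a very general $\sigma\in S$. Let $p'_j$ be the $j$-th tail of $p'$. Then:
\begin{enumerate}
\item there is no nonzero compatible field from $p'$ to a point of $Z_\sigma(\br,\tau)$;
\item for $1\le j\le m$, the pairs consisting of a gallery $V_\sigma=V^0,\dots,V^{j-1}$ of type $(r_1,\dots,r_{j-1})$ and a field $\phi\in C(p'_j,V^{j-1})$ form a set of dimension at most $j-1$.
\end{enumerate}
\end{cor}

\begin{proof}
The first condition is open in $\sigma$, and we may choose $p'$ so that it holds at $\sigma_0$.

Theorem \ref{cone} applies to each $p'_j$. Consider the variety of galleries in 2), with $\sigma$ varying. It has dimension $\dim S+j-1$, and its map $V^{j-1}$ to $\Bun$ is smooth. So the family of cones over it has dimension at most $\dim S+j-1$. Now take a general fibre over $S$.
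\end{proof}

\section{The counting theorem and its consequences}

We return to the data (\ref{data}) and to the notation $Z,M,k$ of Proposition \ref{const}. If $M$ is empty for general $\sigma$, then so is $Z$, and $N_{u,v}^{w,\gamma}=0$. We exclude this case. We choose $p'$ and $\sigma$ as in Corollary \ref{gen}. Being very general, $p'$ corresponds to a curve $f'\in M_{\sigma'}(u,v,w_0wt_{-\gamma})$ for some $\sigma'$. In particular, $F'_i/F'_{i-1}\cong L_i$.

\subsection{A vector bundle on $Z$}

By Proposition \ref{const} 3) and Serre duality, we have $\Ext^1(L_{i+1},F_i\otimes\omega)=0$ everywhere on $Z$. So a field defined on $F'_i$ always extends to $F'_{i+1}$. Hence the mixed Higgs fields from $p'$ to the points of $Z$ form a vector bundle $\cN$, with
\begin{equation}\label{classN}
[\cN]=\sum_i[\RHom(L_{i+1},F_i\otimes\omega)]=-\sum_i[\RHom(F_i,L_{i+1})]^*.
\end{equation}

We define
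$$\cP:=\mathrm{coker}\Bigl(\bigoplus_{j=0}^{m-1}\gb_j\longrightarrow\bigoplus_{j=1}^m\gp_j\Bigr).$$
Here $\gb_0$ is included in $\gp_1$, and $\theta\in\gb_j$ is sent to $(\theta,-\theta)\in\gp_j\oplus\gp_{j+1}$ for $j>0$. Dividing all the lattices by a fixed common sublattice does not change the cokernel, so this is a coherent sheaf.

Let $\cP_j$ be the image of $\gp_1\oplus\dots\oplus\gp_j$. Since $p'$ is fixed, we have
$$\cP_j/\cP_{j-1}\cong\gp_j/\gb_{j-1}\cong\cA_j^+.$$
So $\cP$ is a vector bundle of rank $m$.

Let $\delta:\cN\to\cP$ send $\phi$ to the class of $\hat\phi\in\gp_m$. Descending induction on $j$ gives
\begin{equation}\label{filt}
\delta(\phi)\in\cP_j\iff\hat\phi\in\gb_j\cap\dots\cap\gb_m.
\end{equation}
If this holds and $j>0$, then $\delta(\phi)$ is also the class of $\hat\phi\in\gp_j$. The case $j=0$ of (\ref{filt}) and Corollary \ref{gen} 1) show that $\delta$ is injective on every fibre. Hence
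$$\cE:=\cP/\delta(\cN)$$
is a vector bundle. Its rank is $k$, by (\ref{dim}) and (\ref{classN}).

\begin{prop}\label{euler}
We have $\int_Zc_k(\cE)=(-1)^kN_{u,v}^{w,\gamma}$.
\end{prop}

\begin{proof}
By (\ref{bdry}), the total Chern classes satisfy $c(\cA_j^+)=c(\cA_j)+[\partial_j]$. Expanding the product over $j$, we get
$$\int_Zc(\cE)=\sum_J\int_{Z_J}c(\cN)^{-1}\prod_{j\notin J}c(\cA_j).$$
By (\ref{classN}), the integrand is the Chern class of the dual of the class in Theorem \ref{RR} for $Z_J$. So the term for $J$ is $(-1)^{k-|J|}\chi(\cO_{Z_J})$. Now apply Proposition \ref{const} 2).
\end{proof}

\subsection{Counting the zeros}\label{ss:count}

For $r\in\Z/n$ and $c\in\C$, define $g_r(c)\in G(\!(z)\!)$ by
$$e_a\mapsto ce_a+e_{a+1},\qquad e_{a+1}\mapsto-e_a\qquad(a\equiv r),$$
the other basis vectors being fixed. Let $E_r^-$ be the map that sends $e_a$ to $e_{a+1}$ for $a\equiv r$ and kills the other basis vectors. Let $\gb$ be the algebra of matrices that preserve $\Lambda$.

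On $Z^{(j)}:=Z\setminus(\partial_1\cup\dots\cup\partial_j)$, the chain of $V^i$ for $i\le j$ is $G_i\Lambda$, where
$$G_i:=g_{r_1}(c_1)\cdots g_{r_i}(c_i).$$
This defines a proper map $(c_1,\dots,c_j):Z^{(j)}\to\C^j$. For $f\in M$, the numbers $c_j(f)$ are found one after another, by taking at each step the exceptional chain for the flag $f$. We write $c'_j$ and $G'_j$ for the corresponding data of $f'$.

The element $G_{j-1}E^-_{r_j}(G'_{j-1})^{-1}$ lies in $\gp_j$ and spans $\gp_j/\gb_{j-1}$. Its class is a section $\epsilon_j$ of $\cP_j$, which is regular on $Z^{(j-1)}$. On $Z^{(m)}$, the sections $\epsilon_1,\dots,\epsilon_m$ trivialize $\cP$, and we write $\delta(\phi)=\sum_j\Psi_j\epsilon_j$. Explicitly, set $A_m:=G_m^{-1}\hat\phi\,G'_m\in\gb$. Then $A_{j-1}\in\gb$ and $\Psi_j\in\C$ are defined recursively by
\begin{equation}\label{rec}
g_{r_j}(c_j)\,A_j\,g_{r_j}(c'_j)^{-1}=A_{j-1}+\Psi_jE^-_{r_j}.
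\end{equation}

For $f\in M$, let $\cN_f\subset\C^m$ be the space of vectors $(\Psi_1,\dots,\Psi_m)$ obtained in this way from the mixed Higgs fields from $f'$ to $f$. It has codimension $k$. Let $\Bbbk\subset\C$ be a countable field over which all our data are defined.

\begin{thm}\label{main}
Choose $\psi_1,R_1,\dots,\psi_m,R_m$ in this order, so that the $\psi_j\in\C$ are algebraically independent over $\Bbbk$, each $|\psi_j|$ is small enough, and each $R_j>0$ is large enough, in terms of the earlier choices. Then $(-1)^kN_{u,v}^{w,\gamma}$ is the number of $f\in M$ such that
$$(\psi_1,\dots,\psi_m)\in\cN_f\qquad\text{and}\qquad|c_j(f)|<R_j\quad(1\le j\le m).$$
Each such $f$ is a nondegenerate solution of these $k$ equations.
\end{thm}

\begin{proof}
Let $\zeta_j$ be the image of $\psi_1\epsilon_1+\dots+\psi_j\epsilon_j$ in $\cE$. It is a regular section on $Z^{(j-1)}$.

\smallskip\noindent\emph{Step 1: $\zeta_j$ has no zero on $\partial_j\cap Z^{(j-1)}$.}
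At such a zero there is a field $\phi$ with $\delta(\phi)=\sum_{i\le j}\psi_i\epsilon_i$. By (\ref{filt}), we have
$$\phi\in C(p'_j,V^j)=C(p'_j,V^{j-1}).$$
Moreover, $\delta(\phi)$ is the class of $\hat\phi\in\gp_j$. The coordinates of this class are obtained by running (\ref{rec}) from level $j$, with left-hand side $G_{j-1}^{-1}\hat\phi\,G'_{j-1}$. So they are regular functions of $(c_1,\dots,c_{j-1},\phi)$ alone.

By Corollary \ref{gen} 2), it follows that $(\psi_1,\dots,\psi_j)$ lies in a subvariety of $\C^j$ of dimension at most $j-1$, defined over $\Bbbk$. This contradicts algebraic independence.

\smallskip\noindent\emph{Step 2: extension to all of $Z$.}
Set $\Omega_0:=Z$ and
$$\Omega_j:=\{p\in Z^{(j)}\mid |c_i(p)|<R_i\text{ for }i\le j\}.$$
This set is open in the classical topology, and its closure is a compact subset of $Z^{(j)}$. We construct a continuous section $\tilde\zeta_j$ of $\cE$ on $Z$ that equals $\zeta_j$ on $\Omega_j$ and has no zero outside $\Omega_j$. We start with $\tilde\zeta_0=0$.

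Suppose that $\tilde\zeta_{j-1}$ is given. Take a continuous function $\rho$ with compact support in $Z^{(j-1)}$ that equals $1$ on $\Omega_{j-1}$, and set
$$\tilde\zeta_j:=\tilde\zeta_{j-1}+\psi_j\,\rho\,\epsilon_j.$$
The section $\tilde\zeta_{j-1}$ has no zero on the compact set $Z\setminus\Omega_{j-1}$. If $|\psi_j|$ is small enough, the same holds for $\tilde\zeta_j$.

On $\Omega_{j-1}$ we have $\tilde\zeta_j=\zeta_j$. By Step 1, the zero set of $\tilde\zeta_j$ is therefore a compact subset of $\Omega_{j-1}\setminus\partial_j$. The function $c_j$ is bounded on it. So it lies in $\Omega_j$ once $R_j$ is large enough.

\smallskip\noindent\emph{Step 3: the count.}
The $\epsilon_j$ generate the rank $k$ bundle $\cE$ on the smooth $k$-dimensional variety $Z^{(m)}$, and $\zeta_m$ is a general linear combination of them. By Bertini's theorem, its zeros are nondegenerate and avoid the lower-dimensional set $Z^{(m)}\setminus M$. They are thus the curves $f\in M$ with $(\psi_j)_j\in\cN_f$.

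The zeros of $\tilde\zeta_m$ are the zeros of $\zeta_m$ in $\Omega_m$. Near them $\tilde\zeta_m$ is holomorphic, so each has index $+1$. Their number is the Euler number of $\cE$, which is $(-1)^kN_{u,v}^{w,\gamma}$ by Proposition \ref{euler}.
\end{proof}

\subsection{Consequences}

For $y\in W_\af^-$, let $\mathrm{Gr}_y\subset\mathrm{Gr}$ be the Schubert variety of dimension $\ell(y)$. Let $\odot$ denote the Pontryagin product of Lam--Schilling--Shimozono \cite{LSS}.

\begin{cor}\label{pont}
Let $ut_\alpha,vt_\beta,wt_\mu\in W_\af^-$, and set $\gamma:=\mu-\alpha-\beta$. The coefficient of $[\cO_{\mathrm{Gr}_{wt_\mu}}]$ in $[\cO_{\mathrm{Gr}_{ut_\alpha}}]\odot[\cO_{\mathrm{Gr}_{vt_\beta}}]$ vanishes unless $\gamma\ge0$. In that case, it is $(-1)^k$ times the number of curves in Theorem \ref{main}.
\end{cor}

\begin{proof}
By \cite[\S4.5]{Kat}, the assignment $[\cO_{\mathrm{Gr}_{ut_\alpha}}]\mapsto\cO^uQ^\alpha$ is an embedding of rings into the localized quantum $K$-ring. So the coefficient is $N_{u,v}^{w,\gamma}$.
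\end{proof}

\begin{cor}\label{test}
The recursion $(\ref{rec})$ defines a morphism $\Psi$ from the $m$-dimensional total space of $\cN|_M$ to $\C^m$, and $|N_{u,v}^{w,\gamma}|$ is at most the number of points in its general fibre. In particular, $N_{u,v}^{w,\gamma}=0$ if the Jacobian of $\Psi$ vanishes identically.
\end{cor}

\begin{proof}
The curves in Theorem \ref{main} give distinct points of a general fibre.
\end{proof}

\subsection{Example: $SL(3)$}

We illustrate the equations in the smallest case with a negative coefficient. Let $n=3$, $\{u,v\}=\{s_1,s_2\}$, $w=w_0$ and $\gamma=0$, so that $k=1$. We take $\lambda_1=\lambda_2=-1$ and $\br=(1,2,1,0)$. Let $E_{ij}$ denote the matrix units.

A point of $M$ is the constant flag given by the columns of $G_3$, and $c_4=0$. Its line is spanned by $(c_1c_3-c_2,\,c_3,\,1)$, and its plane also contains $(c_1,1,0)$. The condition at $1$ is that the line lies in a plane $x_1=h_2x_2+h_3x_3$. The condition at $\infty$ is that the plane contains a vector $(b_1,b_2,1)$. Thus $M$ is the hyperbola
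$$c_2=b_2c_1-b_1,\qquad(c_1-h_2)(c_3-b_2)=h_3+h_2b_2-b_1.$$

The mixed Higgs fields are given by
$$G_3^{-1}\hat\phi\,G'_3=\frac{a_1}{1-z}\,(E_{12}+\kappa E_{13})+a_2\Bigl(E_{23}+\frac{E_{13}}{c_3-b_2}\Bigr)+\frac{a_3}{z}E_{13},$$
where $a_1,a_2,a_3\in\C$, and $\kappa\ne0$ depends only on $p'$. The recursion (\ref{rec}) gives $\Psi_4=a_3$. The vector $(\Psi_1,\Psi_2,\Psi_3)$ depends only on the constant term in $z$, and takes the values
$$E_{12}\mapsto(0,0,-1),\qquad E_{13}\mapsto(c_3,-1,0),\qquad E_{23}\mapsto(-1,0,0).$$

After eliminating the $a_i$, the condition $(\psi_j)_j\in\cN_f$ becomes
$$\psi_1+b_2\psi_2+\kappa\psi_3(c_3-b_2)=0.$$
It has one solution. As $\psi_3\to0$, this solution has $c_1\to h_2$ and $c_2\to b_2h_2-b_1$, so it lies in the polydisc. We obtain $N_{s_1,s_2}^{w_0,0}=-1$, in agreement with the product
$$\cO^{s_1}\cdot\cO^{s_2}=\cO^{s_1s_2}+\cO^{s_2s_1}-\cO^{w_0}\in K(\cB).$$

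\end{document}
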